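# Arnold's linked-spheres conjecture on the toroidal annulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1965 Arnold proposed a higher-dimensional Poincaré–Birkhoff theorem. An exact symplectomorphism of $\mathbb T^n\times B^n$ that links each boundary sphere with its image should have $n+1$ distinct fixed points, and $2^n$ counted with multiplicity. We prove the bound $n+1$ for the round ball and determine exactly which smooth domains $B$ satisfy it. For all other domains there are maps satisfying the hypothesis with no fixed point. We also show that the bound $2^n$ fails in high dimensions by an exponential factor, even for the round ball.

## 1. Introduction

All maps between manifolds are $C^\infty$. A *domain* is a compact connected $n$-dimensional submanifold $B\subset\mathbb R^n$ with smooth boundary. Let $\nu$ be its outward unit normal, and let $\Omega=\mathbb T^n\times B$, with coordinates $(q,p)$.

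A diffeomorphism $F$ of $\Omega$ is *globally canonical* if it is homotopic to the identity and $F^*(p\,dq)-p\,dq=d\sigma$ for some function $\sigma$. Fix a lift to $\mathbb R^n\times B$,
$$\tilde F(q,p)=\bigl(q+v(q,p),\,P(q,p)\bigr),$$
where $v$ and $P$ are functions on $\Omega$. The *linking condition* is
$$v\ne0\ \text{ on }\partial\Omega,\qquad d:=\deg\bigl(v(q,\cdot),B,0\bigr)\neq0 .$$
When $B$ is a ball, this says that each sphere $\{q\}\times\partial B$ is disjoint from its image in $\mathbb R^n\times\partial B$ and has linking number $d\ne0$ with it.

Arnold's original conjecture ([A1], [A2, Problem 1965-3]) preceded his conjecture on closed symplectic manifolds. For $B$ a topological ball, it predicts that a globally canonical map satisfying the linking condition has as many fixed points as a function on $\mathbb T^n$ must have critical points:

- **(I)** at least $n+1$ distinct fixed points;
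- **(II)** at least $2^n$ fixed points counted with multiplicity.

### Previous results

For $n=1$ this is the Poincaré–Birkhoff theorem. In higher dimensions the known results need further hypotheses.

- Conley and Zehnder [CZ] treated time-one maps of Hamiltonians that are nondegenerate quadratic polynomials in $p$ near the boundary.
- Golé [Go] treated Hamiltonians on disc cotangent bundles that are given by a Riemannian metric at the boundary.
- Banyaga and Golé proved the conjecture for symplectic twist maps [Go, Theorem 3].
- Fonda and Ureña [FU], and Fonda and Gidoni [FG], obtained both bounds for time maps of Hamiltonian flows, without assuming that $\Omega$ is invariant. They impose conditions comparing $v$ with $\nu$ (indefinite twist, avoiding rays, avoiding cones), which are stronger than linking.

Golé's paper ends by recording that the conjecture itself is open. I know of no later solution for any $n\ge2$.

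### New results

Call $B$ *resonant* if there is $k\in\mathbb Z^n\setminus\{0\}$ with $k\cdot\nu=0$ on a nonempty open subset of $\partial B$. Equivalently, $\partial B$ contains an open piece of a cylinder with rational direction. Strictly convex domains and domains with real-analytic boundary are nonresonant. In particular, the round ball is nonresonant.

Let $\operatorname{Fix}_0F=\{v=0,\ P=p\}\subset\Omega$ be the set of fixed points coming from the chosen lift.

**Theorem A.** *Let $B$ be a nonresonant domain, and let $F$ be globally canonical and satisfy the linking condition.*

1. *$\operatorname{Fix}_0F$ has at least $n+1$ points. If it is finite, the action $\sigma$ takes at least $n+1$ values on it.*
2. *If all its points are nondegenerate, there are at least $2n$ of them.*
3. *Let $m\in\mathbb Z^n$ and $k\ge1$ satisfy $m/k\notin v(\partial\Omega)$ and $\deg(v(q,\cdot),B,m/k)\ne0$, as is the case whenever $m/k$ is near $0$. Then $F$ has at least $n+1$ distinct periodic orbits with $\tilde F^k(q,p)=(q+m,p)$.*

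The map $F$ is not assumed to come from a Hamiltonian flow.

**Theorem B.** *For every resonant domain $B$ there is a globally canonical map of $\mathbb T^n\times B$ that satisfies the linking condition with $d=\pm1$ and has no fixed point.*

Thus **(I) holds for a domain if and only if the domain is nonresonant.** For $n\geq2$ it holds for the round ball, and fails once an arbitrarily small cap is flattened.

**Theorem C.** *Let $N\ge10^4$, and let $B\subset\mathbb R^N$ be the round ball or any domain diffeomorphic to it. There is a globally canonical map of $\mathbb T^N\times B$ that satisfies the linking condition with $d=\pm1$, has only nondegenerate fixed points, and has at most*
$$N^2\,(3/4)^{\lfloor N/150\rfloor}\,2^N<2^N$$
*of them.*

Thus **(II) is false, even for the round ball.** The maps in Theorems B and C are time maps of autonomous Hamiltonian flows, arbitrarily $C^\infty$-close to the identity. For the round ball, Theorem A gives (II) when $n\le2$. We do not decide (II) in the intermediate dimensions.

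### Method

The linking condition provides no isolating block of the kind used in [CZ, Go]. Instead we close up the graph of $F$, at the price of adding critical tori whose signed count is determined by $d$. In the action filtration, these tori are interleaved with the fixed points in an uncontrolled order. A trace argument (§2) shows that $n+1$ levels of fixed points are needed whatever the order. The same interleaving makes it possible to have fewer than $2^n$ points (§§5–6).

## 2. An algebraic lemma

Let $R=\mathbb C[t_1^{\pm1},\dots,t_n^{\pm1}]$ and $\mathfrak m=(t_1-1,\dots,t_n-1)$. Let $K$ be the Koszul resolution of $R/\mathfrak m$. Its differential is $\sum(t_i-1)\iota_i$, where the $\iota_i$ are the contractions on the exterior algebra. Gradings in §§2–3 are cohomological.

A *block complex* is a complex $C=C_1\oplus\dots\oplus C_s$ of free $R$-modules of finite total rank, with block upper triangular differential $D$. Each diagonal block is required to be one of the following:

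- a *free block*, with zero differential;
- a *Koszul block*, which is $K$ with its grading shifted by some $j$, and has sign $(-1)^j$.

The *charge* of $C$ is the sum of the signs of its Koszul blocks.

**Lemma 1.** *Let $C$ be an acyclic block complex with charge $e\neq0$. Then (a) $C$ has at least $n+1$ free blocks, and (b) their total rank is at least $2n$.*

Part (a) is a relative of the class inequality of [ABI]. Its proof uses traces of Atiyah classes, in the spirit of [AL].

*Proof of (a).* Suppose there are at most $n$ free blocks. Cut the list of blocks into at most $n$ consecutive groups, each containing at most one free block. Define two non-unital dg subalgebras $\mathcal J\subset\mathcal I$ of $\operatorname{End}_R(C)$:

- $\mathcal I$ consists of the block upper triangular endomorphisms whose diagonal entries at the free blocks vanish;
- $\mathcal J$ consists of the endomorphisms that are strictly upper triangular with respect to the groups.

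Then $\mathcal J^n=0$. The quotient $\mathcal I/\mathcal J$ is filtered by complexes $\operatorname{Hom}(C_\beta,C_\alpha)$ in which at least one of the two blocks is Koszul. It is therefore acyclic on $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$.

Compute hypercohomology on $U$, with its cup product, using the Čech cover $\{t_i\ne1\}$. The map $\mathbb H^*(U,\mathcal J)\to\mathbb H^*(U,\mathcal I)$ is a multiplicative isomorphism. Hence every $n$-fold product in $\mathbb H^*(U,\mathcal I)$ vanishes.

Differentiate the matrix of $D$ to obtain $\theta_i=\partial D/\partial t_i\in\mathcal I$. These are cocycles of degree one, since $D^2=0$. The class of $\theta_1\cdots\theta_n$ vanishes on $U$, so it lifts to a local cohomology class
$$\Theta\in H^n_{\mathfrak m}(\mathcal I).$$
The supertrace $\operatorname{str}:\mathcal I\to R$ is a chain map. It factors through the contractible complex $\operatorname{End}_R(C)$, so $\operatorname{str}\Theta=0$ in $H^n_{\mathfrak m}(R)$.

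On the other hand, $\operatorname{str}$ on $\mathcal I$ is the signed sum of the supertraces $\operatorname{str}_K$ of the Koszul diagonal entries. Each such entry defines a chain map $\mathcal I\to\operatorname{End}K$. The cohomology of $\operatorname{End}K$ is $\mathfrak m$-torsion, so $H^n_{\mathfrak m}(\operatorname{End}K)=H^n(\operatorname{End}K)$. Each of these maps therefore sends $\Theta$ to $\omega=[\iota_1\cdots\iota_n]$. We obtain
$$e\cdot\operatorname{str}_K(\omega)=0\quad\text{in }H^n_{\mathfrak m}(R).\tag{1}$$

The class $\omega$ is nonzero, because $\iota_1\cdots\iota_n\ne0$ modulo $\mathfrak m$, while all coboundaries vanish modulo $\mathfrak m$.

Finally, $R\Gamma_{\mathfrak m}R=H^n_{\mathfrak m}(R)[-n]$, and $H^n_{\mathfrak m}(R)$ is an injective module. The supertrace pairing identifies $\operatorname{End}K$ with its dual, so
$$H^n_{\mathfrak m}(\operatorname{End}K)=\operatorname{Hom}_R\bigl(H^0(\operatorname{End}K),H^n_{\mathfrak m}(R)\bigr).$$
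Under this identification $\operatorname{str}_K$ is evaluation at the identity. It is injective, because the identity generates $H^0(\operatorname{End}K)=R/\mathfrak m$. This contradicts (1).

*Proof of (b).* Evaluate the variables $t_i$ on a small sphere $S^{2n-1}$ about $(1,\dots,1)\in\mathbb C^n$. A continuous family of acyclic differentials $D$ on a fixed graded vector space defines a class
$$[D+D^*:C^{\rm even}\to C^{\rm odd}]\in\pi_{2n-1}GL(\mathbb C)=\mathbb Z .$$
This class is additive and homotopy invariant, and it changes sign under a shift. For $K$ it is the Bott generator. For $C$ it is zero, since $C$ is acyclic over the whole ball.

Over the sphere, a Koszul block has a continuous contraction. Write $D$ with this block in the middle:
$$D=\begin{pmatrix}D'&a&c\\0&D_K&b\\0&0&D''\end{pmatrix}.$$
The maps $a$ and $b$ are null-homotopic. Conjugation by continuous unipotent matrices therefore removes them, and changes only $c$ besides. Such a conjugation is homotopic to the identity.

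Splitting off all Koszul blocks in this way leaves an acyclic family of class $\pm e$ on the sum of the free blocks. If this sum has rank $2s$, then $\pi_{2n-1}GL_s(\mathbb C)$ is infinite. Hence $s\ge n$. ∎

## 3. Proof of Theorem A

### 3.1. Rigidity at the boundary

Put $f=P\cdot v-\sigma$. Since $d\sigma=P\,(dq+dv)-p\,dq$, we have
$$df=(p-P)\,dq+v\,dP.\tag{2}$$

**Lemma 2.** *On $\partial\Omega$ we have $P=p$, $f=h_0(p)$, and*
$$v(q,p)=\nabla h_0(p)+\tau(q,p)\,\nu(p),$$
*for some functions $h_0$ on $\partial B$ and $\tau$ on $\partial\Omega$. In particular, $v(\mathbb T^n\times\{p\})$ is convex for each $p\in\partial B$.*

*Proof.* The kernel of the symplectic form on $\partial\Omega$ is spanned by $\nu(p)\cdot\partial_q$. The map $F$ preserves this line field, so $P(\cdot,p)$ is constant along lines of direction $\nu(p)$.

By nonresonance and Baire's theorem, these lines are dense in $\mathbb T^n$ for a dense set of $p\in\partial B$. For such $p$, the map $P(\cdot,p)$ is a constant $p'$. By (2), the form $(p-p')\,dq$ is exact on $\mathbb T^n$, so $p'=p$. By continuity, $P=p$ on all of $\partial\Omega$.

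Now (2) reads $df=v\,dp$ on $\partial\Omega$, which gives the two formulas. The set $v(\mathbb T^n\times\{p\})$ is a connected subset of a line, hence convex. ∎

### 3.2. Closing up the graph

By (2), the map $(q,p)\mapsto(q,P;\,p-P,\,v)$ embeds $\Omega$ as an exact Lagrangian $L\subset T^*\Omega$ with primitive $f$. Its intersections with the zero section are the points of $\operatorname{Fix}_0F$, where $f=-\sigma$. An intersection is transverse exactly when the fixed point is nondegenerate.

The projection $(q,p)\mapsto(q,P)$ sends interior points to interior points. It is the identity on $\partial\Omega$. It is also a local diffeomorphism there, because the normal derivative of the normal component of $P$ is positive. So over a collar of $\partial\Omega$, the Lagrangian $L$ is the graph of $dS$, where $S$ is $f$ expressed in the base coordinates.

Write points near $\partial B$ as $y+r\nu(y)$ with $y\in\partial B$. By Lemma 2,
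$$S=h_0(y)+r\,\tau(q,y,r)\qquad(r\le0),$$
where $\tau(q,y,0)$ is the function in that lemma. Extend $\tau$ smoothly to small $r>0$, and let $\bar\tau(y,r)$ be its average over $q$.

For small $\varepsilon>0$ choose $\rho(r)$ equal to $r$ near $0$ and to $0$ for $r\ge\varepsilon$, with $|\rho|\le\varepsilon$ and $-\varepsilon\le\rho'\le1$. For $0\le r\le2\varepsilon$ set
$$\hat S=h_0+r\bar\tau+\rho(r)(\tau-\bar\tau).$$
The gradient of $\hat S$ in the $p$ variables is within $O(\varepsilon)$ of
$$\nabla h_0(y)+\bigl(s\,\tau(q,y,0)+(1-s)\,\bar\tau(y,0)\bigr)\nu(y),\qquad s=\max(\rho',0).$$
By Lemma 2 this vector lies in the compact set $v(\partial\Omega)$, which does not contain $0$. So $\hat S$ has no critical points when $\varepsilon$ is small.

For the same reason $h_0+r\bar\tau$ has no critical points for $|r|\le2\varepsilon$. On $\partial B$ its gradient is homotopic to $v(q,\cdot)$ through nonvanishing fields. Extend it to a Morse function $h$ on $S^n=\mathbb R^n\cup\{\infty\}$. By the Poincaré–Hopf theorem,
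$$\sum_{z\in\operatorname{Crit}h\setminus B}(-1)^{\operatorname{ind}z}=\chi(S^n)-d.\tag{3}$$

Let $M=\mathbb T^n\times S^n$, and extend $\hat S$ by $h$ to the rest of $M\setminus\Omega$. Then
$$\hat L=L\cup\operatorname{graph}d\hat S$$
is a closed, connected, embedded exact Lagrangian in $T^*M$. We still write $f$ for its primitive. It meets the zero section in $\operatorname{Fix}_0F$ and in the tori $\mathbb T^n\times\{z\}$, for $z\in\operatorname{Crit}h\setminus B$.

### 3.3. The block complex

We use the following result; see [Gu, Theorem 26.1] and [Ik, Theorem 3.13].

**Guillermou's theorem.** *Let $M$ be a closed connected manifold and $\hat L\subset T^*M$ a closed connected exact Lagrangian with primitive $f$. There is a bounded complex $\mathcal F$ of sheaves of $\mathbb C$-vector spaces on $M\times\mathbb R$ that is zero for $t\ll0$ and is the constant sheaf $\mathbb C$ for $t\gg0$. Away from the zero section its microsupport is*
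$$\{(x,t;-\lambda\xi,\lambda):(x,\xi)\in\hat L,\ t=f(x,\xi),\ \lambda>0\},$$
*and $\mathcal F$ is simple along this set.*

Simple means that the local Morse group at a transverse critical point is one-dimensional.

Assume that $\operatorname{Fix}_0F$ is finite. Call the finitely many values of $f$ on $\hat L\cap M$ *critical*. For a local system $\mathcal L$ on $M$ put
$$X_a(\mathcal L)=R\Gamma(\{t<a\};\mathcal F\otimes\mathcal L),\qquad \Phi_c(\mathcal L)=R\Gamma_{\{t\ge c\}}(\mathcal F\otimes\mathcal L)\big|_{t=c}.$$
Tensoring with $\mathcal L$ does not enlarge the microsupport. By microlocal Morse theory [KS, §5.4], $X_a$ does not change across noncritical values. If $c$ is the only critical value in $[a,b]$, with $a<c<b$, there is an exact triangle
$$R\Gamma(M;\Phi_c(\mathcal L))\to X_b(\mathcal L)\to X_a(\mathcal L).\tag{4}$$
Here $\Phi_c(\mathcal L)$ is supported on the components of $\hat L\cap M$ with value $c$. Also $X_a=0$ for $a\ll0$. Since the microsupport lies in $\{\lambda\ge0\}$, restriction to large $t$ gives $X_a(\mathcal L)=R\Gamma(M;\mathcal L)$ for $a\gg0$.

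Let $\mathcal R$ be the local system of free rank-one $R$-modules with monodromy $t_i$ around the $i$-th circle of $\mathbb T^n$. Then $R\Gamma(\mathbb T^n;\mathcal R)\simeq K[-n]$. We compute the contributions to (4) for $\mathcal L=\mathcal R$.

*Tori.* Over $M\setminus\Omega$, use the coordinates $(x,t-\hat S(x))$. By [KS, Proposition 5.4.5], $\mathcal F$ is locally pulled back from $\mathbb R$. Its microsupport and its values at the two ends then give $\mathcal F\simeq\mathbb C_{\{t\ge\hat S\}}$ there. So ordinary Morse–Bott theory applies, and $\mathbb T^n\times\{z\}$ contributes $K[-n-\operatorname{ind}z]$.

*Fixed points.* Let $x$ be a fixed point with value $c$, and put $V_x=\Phi_c(\mathbb C)_x$. We claim that $V_x$ has finite-dimensional cohomology and that $x$ contributes $V_x\otimes_{\mathbb C}R$.

Suppose $[a-\delta,a+\delta]$ contains no critical value. Choose $\varphi:M\to(-\delta,\delta)$ with $\operatorname{graph}d\varphi$ transverse to $\hat L$. The isomorphism $X_{a+\delta}(\mathbb C)\to X_{a-\delta}(\mathbb C)$ factors through $R\Gamma(\{t-\varphi<a\};\mathcal F)$. That complex has finite-dimensional cohomology, by simplicity and Morse theory for $t-\varphi$. Hence so does $X_a(\mathbb C)$, and by (4) so does $V_x$.

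For noncritical $a$, the complex $X_a$ also equals the cohomology over a compact set $M\times[-A,a]$, which commutes with direct sums. So for the constant system $R$ we have $X_a(R)=X_a(\mathbb C)\otimes R$. By (4), the natural map $\Phi_c(\mathbb C)\otimes R\to\Phi_c(R)$ is an isomorphism on global cohomology. It is therefore an isomorphism at each isolated point of the support. Since $\mathcal R$ is constant near $x$, the claim follows.

*Conclusion.* A morphism in the derived category between bounded free complexes is represented by a chain map. The triangles (4) therefore represent
$$R\Gamma(M;\mathcal R)\simeq K[-n]\oplus K[-2n]$$
by a block complex. It has one Koszul block for each torus, and one free block $\bigoplus_{f(x)=c}H^*(V_x)\otimes R$ for each value $c$ of $f$ on $\operatorname{Fix}_0F$.

Take the cone of a quasi-isomorphism from $K[-n]\oplus K[-2n]$ to this complex. It is an acyclic block complex, and by (3) its charge is
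$$(-1)^n\bigl(\chi(S^n)-d\bigr)-(-1)^n\chi(S^n)=\pm d\ne0.$$
Lemma 1(a) gives part 1 of Theorem A. At a nondegenerate fixed point, $H^*(V_x)$ is one-dimensional, so Lemma 1(b) gives part 2.

### 3.4. Periodic orbits

The lift $\tilde F^k-(m,0)$ of $F^k$ has displacement $v_k=\sum_{i<k}v\circ F^i-m$. By Lemma 2, for $p\in\partial B$ both $v_k/k$ and $v-m/k$ lie in the convex set $v(\mathbb T^n\times\{p\})-m/k$, which does not contain $0$. They have the same degree, so this lift satisfies the linking condition.

Its action $\sum_{i<k}\sigma\circ F^i$ is constant along each $k$-periodic orbit. By part 1 there are either infinitely many such orbits or $n+1$ orbits with distinct actions. This proves part 3. ∎

## 4. Proof of Theorem B

Both counterexamples use the following observation.

**Lemma 3.** *Let $H$ be a function on $\Omega$ whose Hamiltonian vector field is tangent to $\partial\Omega$. Suppose $\nabla_pH\ne0$ on $\partial\Omega$ and $\deg(\nabla_pH(q,\cdot),B,0)=d\ne0$. For small $t>0$, the time-$t$ map is globally canonical and satisfies the linking condition with degree $d$. Its fixed points are exactly the critical points of $H$, and they are nondegenerate if $H$ is Morse.*

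*Proof.* Hamiltonian maps are exact, and $v=t\nabla_pH+O(t^2)$. The periods of nonconstant closed orbits of a smooth vector field on a compact manifold are bounded below [Y]. At a critical point the derivative is $\exp(tJ\operatorname{Hess}H)$, which has no eigenvalue $1$ for small $t>0$ when the Hessian is invertible. ∎

The next lemma is an infinitesimal form of the phenomenon behind the planar examples of [MU, LW].

**Lemma 4.** *Let $I$ be an open interval. There are an embedded circle $\gamma$ winding once around $\mathbb T^1\times I$, a regular defining function $w$ of $\gamma$, and a compactly supported function $G(q,p)$ such that $G_q>0$ on $\gamma$ and $G_p=\mu w$ near $\gamma$, with $\mu>0$.*

*Proof.* Take a unit-speed curve $\gamma(s)=(q(s),p(s))$ with one S-shaped bend, so that $q'$ has exactly two zeros $s_1,s_2$ and changes sign at both. Choose $w$ with $dw=q'\,dp-p'\,dq$ along $\gamma$.

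Since $q'$ takes both signs, there is a function $\phi>0$ on $\gamma$ with $\phi'(s_i)<0$ and $\oint\phi\,dq=0$. The last condition lets us choose $G_0$ with $dG_0=\phi\,dq$ at all points of $\gamma$. Then $\partial_pG_0=\mu_0w$ near $\gamma$, for a smooth function $\mu_0$. At $s_i$,
$$\phi'=p'\,\partial_p\partial_qG_0=p'\mu_0w_q=-\mu_0,$$
so $\mu_0(\gamma(s_i))>0$.

Put $G=G_0+\tfrac C2w_pw^2$ near $\gamma$, and cut it off. Along $\gamma$ we have $G_q=\phi$ and $\mu=\mu_0+C(q')^2$, which is positive for large $C$. ∎

*Proof of Theorem B.* Write $p=(p_1,p')$. After a symplectic change of coordinates from $GL_n(\mathbb Z)$ and a translation in $p$, we may assume
$$B\cap(I\times U)=I\times B'.$$
Here $U$ is a neighbourhood of $0\in\mathbb R^{n-1}$, and $0$ is a smooth boundary point of $B'\subset U$, with outward normal $\nu'$.

Take $G(q_1,p_1)$ and $\gamma$ from Lemma 4, and make the following choices in order.

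- $\psi(q_1,p_1)$ equals $1$ near $\gamma$, and is supported in a compact annulus in which $G_{p_1}$ vanishes only on $\gamma$.
- $\chi(p')$ has compact support in $U$ and equals $1$ near $0$.
- $A$ is a constant with $A>\max|G\,\nabla\chi|$.
- $g_0$ has compact support, and $A\nu'\cdot p'+g_0(p')$ has exactly two critical points, both nondegenerate, located at $\pm\nu'$. This is the usual birth of a cancelling pair.

For small $\varepsilon>0$ put $g(p')=\varepsilon g_0(p'/\varepsilon)$, and define
$$H=A\,\nu'\cdot p'+\chi(p')\,G(q_1,p_1)+\psi(q_1,p_1)\,g(p').$$
The velocity $\dot p=-\nabla_qH$ is parallel to the $p_1$-axis and vanishes outside $I\times U$. So the flow preserves $\Omega$.

Suppose $\nabla_pH=0$ at some point. By the choice of $A$, we have $\psi\nabla g\ne0$ there. Hence $\chi=1$ nearby, and $G_{p_1}+g\psi_{p_1}=0$. On the support of $d\psi$, the function $|G_{p_1}|$ is bounded below, while $g=O(\varepsilon)$. It follows that $(q_1,p_1)\in\gamma$, and then that $p'=\pm\varepsilon\nu'$.

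The point $-\varepsilon\nu'$ is interior to $B'$, and $\varepsilon\nu'$ lies outside $B'$. So the zeros of $\nabla_pH$ in $\Omega$ form the set
$$\{(q_1,p_1)\in\gamma,\ p'=-\varepsilon\nu'\},$$
which misses $\partial\Omega$. On this set $H_{q_1}=G_{q_1}>0$, so $H$ has no critical point.

At these zeros, the Hessian of $H$ in $p$ is the direct sum of the number $\mu q'(s)$ and a fixed invertible matrix. Hence the degree of $\nabla_pH(q,\cdot)$ is, up to sign, the degree of $\gamma\to\mathbb T^1$. It equals $\pm1$, and Lemma 3 finishes the proof. ∎

## 5. A tower with few cells

We now construct the homotopy-theoretic model for Theorem C. Let
$$n=3m\ge3,\qquad r=6^m,\qquad\pi=\mathbb Z^n,\qquad\Lambda=\mathbb Z[\pi]=\mathbb Z[t_1^{\pm1},\dots,t_n^{\pm1}].$$
We work with spectra with a $\pi$-action, that is, modules over the commutative ring spectrum $\mathbf P=\Sigma^\infty_+\pi$. Tensor products are taken over $\mathbf P$. Let
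$$\mathbf T=\Sigma^\infty_+\mathbb R^n=\bigotimes_i\operatorname{cone}(t_i-1:\mathbf P\to\mathbf P),$$
which is the sphere spectrum with trivial action.

A *tower* for $X$ is a finite sequence $0=X_0\to X_1\to\dots\to X_s\simeq X$ in which each cone is either $\Sigma^j\mathbf P$ (a *cell* of degree $j$) or $\Sigma^j\mathbf T$ (a *torus* of degree $j$). Its *cost* is the number of cells. Its *charge* is the sum of $(-1)^j$ over the tori.

In an exact triangle $X'\to X\to X''$, towers for $X'$ and $X''$ concatenate to a tower for $X$. Costs and charges add. Suspension reverses the charge.

**Proposition 5.** *The zero module has a tower of charge $\pm1$ and cost at most $504\,n^2r$, with all degrees in $[-n,8n]$.*

The saving from $8^m$ to $6^m$ comes from multiplication by a three-form, as in the cup homology of [KM, Ma]. Iyengar and Walker [IW] used a two-form to obtain small free complexes. The interleaving of cells and tori is essential here: if all cells were consecutive, the characteristic-two rank theorem of [V] would force at least $2^n$ of them.

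For the residue field $\kappa$ of a prime of $\Lambda$, write
$$b_j^\kappa(X)=\dim_\kappa H_j\bigl(C_*(X)\otimes^L_\Lambda\kappa\bigr).$$

### Step 1. A module with small Betti numbers

Choose degree-one maps $\mathbb T^3\to S^3$ on the $m$ factors of $\mathbb T^n$. Multiply them in the group $S^3$ to obtain $g:\mathbb T^n\to S^3$. The generator of $H^3(S^3)$ pulls back to
$$\eta=x_1x_2x_3+\dots+x_{n-2}x_{n-1}x_n,$$
where the $x_i$ form the standard basis of $H^1(\mathbb T^n)$.

Let $Y\to\mathbb T^n$ be the pullback of the path fibration of $S^3$. Let $\tilde Y\to\mathbb R^n$ be its $\pi$-cover, and put $\mathbf Y=\Sigma^\infty_+\tilde Y$. The homology of $\mathbf Y$ is free of rank one over the Pontryagin ring $H_*(\Omega S^3)=\mathbb Z[u]$, where $|u|=2$. Since $S^3$ is simply connected, $\pi$ acts trivially on this homology.

Concatenation with loops in $S^2\subset\Omega S^3$ gives an equivariant map $\tilde Y\times S^2\to\tilde Y$ over $\mathbb R^n$. Restricting stably to the fibre of $\Sigma^\infty_+S^2\to\mathbb S$ gives a map $u:\Sigma^2\mathbf Y\to\mathbf Y$ whose composite with $\mathbf Y\to\mathbf T$ is null. The induced map $\operatorname{cone}(u)\to\mathbf T$ is a homology isomorphism of connective spectra, hence an equivalence. Therefore
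$$M_k:=\operatorname{cone}(u^k:\Sigma^{2k}\mathbf Y\to\mathbf Y)$$
has a tower consisting of $k$ tori, of degrees $0,2,\dots,2k-2$.

We claim that
$$b_j^\kappa(\mathbf Y)\le r\qquad\text{for all $j>n$ and all $\kappa$}.\tag{5}$$
If some $t_i\ne1$ in $\kappa$, the twisted homology of $\mathbb T^n$ vanishes, and hence so does that of $Y$.

Otherwise, use the cohomology Serre spectral sequence of $Y\to\mathbb T^n$. Each even row is a copy of $H^*(\mathbb T^n;\kappa)$. By comparison with the path fibration, $d_3$ is multiplication by $\pm\eta$. So every positive even row of $E_4$ is the homology of $(H^*(\mathbb T^n;\kappa),\eta\wedge)$. This homology has dimension $6$ for $m=1$, and dimension $6^m$ in general by the Künneth formula. Only positive rows contribute in a total degree $j>n$, and each column contributes at most once. This proves (5).

### Step 2. Removing cells

We use two results from commutative algebra. The ring $\Lambda$ has dimension $n+1$, so by Forster's theorem [F] a finitely generated $\Lambda$-module $Q$ can be generated by $\max_\kappa\dim(Q\otimes\kappa)+n+1$ elements. By Swan's theorem [S], finitely generated projective $\Lambda$-modules are free.

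Let $X$ be $(j-1)$-connected, with finitely generated homology over $\Lambda$ in each degree. Put $e=\max_\kappa b_j^\kappa(X)+n+1$. By the theorems of Forster and Hurewicz, there is a triangle
$$\Sigma^j\mathbf P^{\oplus e}\to X\to X^+$$
with $X^+$ $j$-connected. The long exact sequence gives
$$b^\kappa_{j+1}(X^+)=b^\kappa_{j+1}(X)+e-b^\kappa_j(X),\qquad b_i^\kappa(X^+)=b_i^\kappa(X)\quad(i>j+1).\tag{6}$$

Apply this repeatedly to $\mathbf Y$, starting at $j=0$. We obtain a cell structure on $\mathbf Y$, with cellular complex $(C_*,\partial)$. Put $a=n+1$, let $E$ be the $a$-skeleton, and let $Z=\mathbf Y/E$. Then $Z$ is $a$-connected, and we claim that
$$b_j^\kappa(Z)\le3r\qquad\text{for all $j$ and $\kappa$}.\tag{7}$$

Only $j=a+1$ needs proof. Let $X$ be $\mathbf Y$ modulo its $(a-1)$-skeleton, so that $Z=X^+$ and
$$b_a^\kappa(X)=\operatorname{rk}C_a-\operatorname{rk}_\kappa\partial_{a+1}.$$
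The generic ranks satisfy $\operatorname{rk}\partial_{a+1}+\operatorname{rk}\partial_a\le\operatorname{rk}C_a$, and specialization can only lower ranks. Hence
$$0\le\operatorname{rk}\partial_{a+1}-\operatorname{rk}_\kappa\partial_{a+1}\le\operatorname{rk}C_a-\operatorname{rk}_\kappa\partial_a-\operatorname{rk}_\kappa\partial_{a+1}=b_a^\kappa(\mathbf Y)\le r.$$
So $b_a^\kappa(X)$ varies by at most $r$ as $\kappa$ varies. By (5) and (6), $b_{a+1}^\kappa(Z)\le2r+n+1\le3r$.

### Step 3. Pairs of copies of $E$

**Lemma 6.** *For $k\ge n$, the module $G_k=\Sigma E\oplus\Sigma^{2k}E$ has a tower of charge $-k$ and cost at most $42k^2r$, with degrees in $[-n,n+2k+2]$.*

*Proof.* The module $M_k$ can also be built from cells of degrees $0,\dots,2k-2+n$, while $\Sigma^{2k}Z$ is $(a+2k)$-connected. So the map $\Sigma^{-1}M_k\to\Sigma^{2k}\mathbf Y$ lifts to $\Sigma^{2k}E$. Let $E'$ be the cone of a lift. By the octahedral axiom we have triangles
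$$\Sigma^{-1}M_k\to\Sigma^{2k}E\to E',\qquad E'\to\mathbf Y\to\Sigma^{2k}Z.\tag{8}$$
The module $E'$ is built from finitely many cells, with degrees in $[0,a+2k]$.

*A map that factors through tori.* Put
$$\Gamma_s=\bigotimes_i\operatorname{fib}\bigl((t_i-1)^s:\mathbf P\to\mathbf P\bigr),$$
with its natural map to $\mathbf P$. It is built from cells with degrees in $[-n,0]$. It also has a tower of $s^n$ tori of degree $-n$.

Each localization $\mathbf Y[(t_i-1)^{-1}]$ is connective with zero homology, so it vanishes. Hence $\operatorname{hocolim}_s\Gamma_s\otimes\mathbf Y\simeq\mathbf Y$. Since $E$ is finite, the inclusion $E\to\mathbf Y$ lifts to some $\Gamma_s\otimes\mathbf Y$. The module $\Gamma_s\otimes\Sigma^{2k}Z$ is $(a+2k-n)$-connected, so by (8) it lifts further to a map
$$\alpha:E\to A:=\Gamma_s\otimes E'.$$
The module $A$ has a tower consisting only of tori, with degrees in $[-n,2k+1]$. Let $i:E\to E'$ be the composite of $\alpha$ with $A\to E'$. It is a lift of $E\to\mathbf Y$.

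*The cone of $i$ has few cells.* The octahedral axiom gives a triangle
$$\operatorname{cone}(i)\to Z\to\Sigma^{2k}Z.$$
So $\operatorname{cone}(i)$ is $a$-connected, and by (7) all its Betti numbers are at most $6r$. They vanish above degree $a+2k$, by the dimensions of the cells of $E$ and $E'$.

Apply the procedure of Step 2 in degrees $j=a+1,\dots,a+2k$. By (6), it uses at most $7r(j-a)\le14kr$ cells in degree $j$. What remains is a finite module whose Betti numbers are concentrated in degree $a+2k+1$, where they are at most $14kr$. Its homology is therefore a projective module in that degree, hence free. So it is a sum of at most $14kr$ cells. In total, $\operatorname{cone}(i)$ has a tower with no tori and at most $(2k+1)\,14kr\le42k^2r$ cells.

*Replacing $i$ by zero.* Since $i$ factors through $\alpha$, the two maps $(i,\alpha)$ and $(0,\alpha)$ from $E$ to $E'\oplus A$ differ by a shear of the target. They have the same cone $C$, so there are triangles
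$$A\to C\to\operatorname{cone}(i),\qquad C\to E'\oplus\Sigma E\to\Sigma A.$$
The charges of $A$ and $\Sigma A$ cancel. Thus $E'\oplus\Sigma E$ has a tower of charge zero and cost at most $42k^2r$.

Finally, (8) gives a triangle $\Sigma^{-1}M_k\to G_k\to E'\oplus\Sigma E$, which adds $k$ tori of odd degree. All degrees used lie in $[-n,n+2k+2]$. ∎

### Step 4. Proof of Proposition 5

Pair the summands of
$$X=\Sigma E\oplus\Sigma^{2n}E\oplus\Sigma^{4n-1}E\oplus\Sigma^{6n-2}E$$
in two ways:
$$G_n\oplus\Sigma^{4n-2}G_n\ \simeq\ X\ \simeq\ G_{3n-1}\oplus\Sigma^{2n-1}G_n.$$
By Lemma 6, the left side has a tower of charge $-2n$. The right side has a tower of charge $-(3n-1)+n=-2n+1$.

Use one tower for $X$ and the suspension of the other for $\Sigma X$ in the triangle $X\to0\to\Sigma X$. This gives a tower for $0$ of charge $\pm1$. Its cost is at most $42r(3n^2+9n^2)=504\,n^2r$, and its degrees lie in $[-n,7n+1]$. ∎

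## 6. Proof of Theorem C

Put $m=\lfloor N/150\rfloor$ and $n=3m$, so that $N\ge50n$. Suspend the tower of Proposition 5 so that its degrees lie in $[13n,22n]$. Denote it by $X_0\to\dots\to X_s\simeq0$, and let $c$ be its cost.

### Step 1. Realizing the tower by handles

We construct parallelizable compact $(n+N)$-manifolds
$$\mathbb T^n\times D^N=W_0\subset W_1\subset\dots\subset W_s$$
with fundamental group $\pi$ and with $\Sigma^\infty(\tilde W_i/\tilde W_0)\simeq X_i$. Each is obtained from the previous one by adding a collar and attaching $Q\times D^j\times D^l$ along $Q\times S^{j-1}\times D^l$. Here $Q$ is a point for a cell of degree $j$, and $Q=\mathbb T^n$ for a torus of degree $j$. In both cases $l\ge28n$ and $\dim(Q\times S^{j-1})<23n$.

Suppose $W_i$ has been built. The next attaching map of the tower is a stable equivariant map
$$\tilde Q_+\wedge S^{j-1}\to\tilde W_i/\tilde W_0,\qquad\tilde Q=\pi\text{ or }\mathbb R^n.$$
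The source is a free based $\pi$-complex of dimension less than $23n$, and the target is $(13n-1)$-connected. By Freudenthal's theorem and obstruction theory, this map is represented by an equivariant map of spaces.

Since $\tilde W_0$ is contractible, $\tilde W_i\to\tilde W_i/\tilde W_0$ is an underlying homotopy equivalence. So the map lifts, up to homotopy, and descends to a map
$$\beta:Q\times S^{j-1}\to W_i$$
whose restriction to $Q\times\{*\}$ is the standard inclusion into $W_0$. Attaching $Q\times D^j$ along $\beta$ realizes the cone $X_{i+1}$.

The dual handles show that $(W_i,\partial W_i)$ is $(28n-1)$-connected. By general position, $\beta$ is homotopic to an embedding in $\partial W_i$. Its normal bundle is stably trivial and has rank $l>23n$, so it is trivial. The map
$$[Q\times S^{j-1},O(l)]\to[Q\times S^{j-1},O(n+N)]$$
is onto. We can therefore choose the normal framing so that the parallelization extends over the handle. This defines $W_{i+1}$.

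Put $W=W_s$. Since $X_s\simeq0$, we have $H_*(\tilde W,\tilde W_0)=0$. The handles have index and coindex at least $3$, so $W\setminus\operatorname{int}W_0$ is an $h$-cobordism. The Whitehead group of $\mathbb Z^n$ vanishes [BHS]. The $s$-cobordism theorem then gives $W\cong\mathbb T^n\times D^N$, compatibly with the fundamental groups.

The handle decomposition gives a Morse–Bott function $H$ on $W$ that is constant and regular on $\partial W$, where it attains its maximum. Its critical set consists of:

- $c$ nondegenerate points;
- one torus of index $0$, in $W_0$;
- one torus of index $j$ for each torus of degree $j$ in the tower.

Each critical torus is homotopic to the standard one. Near it there are coordinates $(q,x,y)\in\mathbb T^n\times\mathbb R^j\times\mathbb R^{N-j}$ in which
$$H=h(x,y):=\text{const}-|x|^2+|y|^2.$$

### Step 2. Cutting out the critical tori

Choose a gradient-like field for $H$ that is standard in these coordinates. From each critical torus, follow the trajectories leaving in the positive $y_1$ direction. They sweep out a manifold of dimension $n+1$. The trajectories ending at any critical component form a manifold of dimension at most $23n$. So for a generic field, all our trajectories reach $\partial W$.

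Transport the coordinates along the flow, parametrized by the value of $H$. For each critical torus this gives an embedding
$$\Phi:\mathbb T^n\times V\to W,\qquad H\circ\Phi=h.$$
Here $V$ is a thin neighbourhood, in $\{h\le H(\partial W)\}$, of the segment of the positive $y_1$-axis from the origin to the level $H(\partial W)$. The images of these embeddings are disjoint. We take $V$ invariant under the group $O(N-j-1)$ acting on $y_2,\dots,y_{N-j}$. We identify it equivariantly with $D^{N-1}\times[0,1]$, with $D^{N-1}\times\{0\}$ at the boundary level.

We claim that, after a diffeomorphism of $W=\mathbb T^n\times D^N$, each $\Phi$ is a product $\mathrm{id}\times\phi$.

First, the tori $\Phi(\mathbb T^n\times\{(0,0)\})$ in $\partial W=\mathbb T^n\times S^{N-1}$ are homotopic to standard ones. By general position they are simultaneously isotopic, as parametrized tori, to disjoint tori $\mathbb T^n\times\{\mathrm{pt}\}$.

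Next, the normal framing given by $\Phi$ differs from a constant framing by an element of $[\mathbb T^n,O(N-1)]$. Since $N-j-1>n$, we can cancel this element by precomposing $\Phi$ with a family of rotations $\mathbb T^n\to O(N-j-1)$. This preserves the identity $H\circ\Phi=h$.

The claim now follows from uniqueness of tubular neighbourhoods and collars, together with isotopy extension.

Thus $H$ is independent of $q$ over each finger $\phi(V)\subset D^N$. Push $\partial D^N$ inward along each finger, past the critical point of $h$. The result is a smooth ball $B_0\subset D^N$.

On $\mathbb T^n\times B_0$, the function $H$ has exactly $c$ critical points, all interior and nondegenerate. On $\mathbb T^n\times\partial B_0$ we have $\nabla_qH=0$ and $dH\ne0$, so $\nabla_pH\ne0$.

The degree of $\nabla_pH(q,\cdot)$ on $D^N$ is $1$, since this field points outward. The part removed from a finger of index $j$ contributes $(-1)^j$. Counting also the torus in $W_0$, we get
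$$\deg\bigl(\nabla_pH(q,\cdot),B_0,0\bigr)=1-(1+\text{charge})=\pm1.$$
These properties are preserved by diffeomorphisms in the variable $p$, so we may replace $B_0$ by $B$.

### Step 3. The remaining angles

Let $\chi$ be a function with compact support in the interior of $\mathbb T^n\times B$ that equals $1$ near the critical points of $H$. On $\mathbb T^N\times B$ put
$$H'=H+\varepsilon\chi\sum_{i=n+1}^N\cos2\pi q_i.$$
For small $\varepsilon>0$ this is a Morse function with exactly $c\,2^{N-n}$ critical points. It equals $H$ near the boundary, so Lemma 3 applies with $d=\pm1$. The resulting map has only nondegenerate fixed points, and their number is
$$c\,2^{N-n}\le4536\,m^2\,(3/4)^m\,2^N\le N^2\,(3/4)^m\,2^N.$$
For $N\ge10^4$ we have $m\ge66$, and then $N^2(3/4)^m<\bigl(150(m+1)\bigr)^2(3/4)^m<1$. ∎
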